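\documentclass[12pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\meas}{\operatorname{meas}}

\begin{document}

\title{The distribution of lattice points in hyperbolic annuli}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The number of lattice points in a thin elliptic annulus of random
radius is conjectured to be Poissonian when the area is fixed (Berry
and Tabor), and Gaussian when the area grows while the width shrinks
(Bleher and Lebowitz). We prove both laws for long arcs of the
hyperbolas $x^2-\alpha y^2=\mathrm{const}$, for every lattice and
almost every $\alpha$. In particular, the gaps between the values of
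$m^2-\alpha n^2$, and of almost every indefinite binary quadratic
form, are exponentially distributed when the variables are at most $R$
and the values are of size $R^{\gamma}$, for any $0<\gamma<2$. The
Gaussian law is obtained for all widths down to a fixed negative power
of the radius.
\end{abstract}

\section{Introduction}

Let $\Lambda\subset\R^2$ be a lattice of covolume one, and let $Q$ be
a positive definite binary quadratic form. The number of points of
$\Lambda$ in the annulus $t<\sqrt{Q}\le t+\rho$ is on average its
area. One would like to know how it fluctuates when $t$ is drawn
uniformly from $[T,2T]$ and $T\to\infty$. There are three regimes.

\medskip\noindent (1) In the {\em macroscopic regime} $\rho$ does not
tend to zero. Limiting distributions exist and are not Gaussian, by
work of Heath-Brown \cite{HB}, Bleher \cite{B}, and Bleher and
Lebowitz \cite{BL1}.

\medskip\noindent (2) In the {\em mesoscopic regime} $\rho\to0$ and
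$\rho T\to\infty$. Bleher and Lebowitz \cite{BL1,BL2} found the
variance and conjectured a Gaussian law. Hughes and Rudnick \cite{HR}
proved it for the circle, and Wigman \cite{W} for the ellipses
$x^2+\alpha y^2\le t^2$ with $\alpha$ transcendental and strongly
Diophantine. Both theorems require $\rho\gg T^{-\delta}$ for {\em
every} $\delta>0$.

\medskip\noindent (3) In the {\em microscopic regime} the area is
fixed. Berry and Tabor \cite{BT} conjectured that for generic $Q$ the
count is Poissonian, and the gaps between the values of $Q$ are
exponentially distributed. The results for quadratic forms concern
correlations of bounded order. For the pair correlation see Sarnak
\cite{Sa}, Eskin, Margulis and Mozes \cite{EMM}, Marklof \cite{Mk},
and Kim, Marklof and Welsh \cite{KMW}; for the triple correlation see
Aistleitner, Blomer and Radziwi\l\l\ \cite{ABR}. Sinai \cite{Si},
Major \cite{Ma} and Minami \cite{Mi} obtained the Poisson law itself,
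after replacing the ellipse by a rough random curve with infinitely
many parameters.

\medskip
The method of moments meets the same obstacle in (2) and (3). Once
$\rho$ is a negative power of $T$, the averaging over $t$ and over
finitely many parameters controls only finitely many moments.

In this paper we get around this obstacle for the {\em indefinite}
forms
\begin{equation*}
q(x,y)=x^2-\alpha y^2,\qquad \alpha>0.
\end{equation*}
A hyperbolic annulus has infinite area, so we count only points with
$x>0$ and $0<y\le R$. Where $q\asymp T^2$, this region spans a
hyperbolic angle $J+O(1)$, with
\begin{equation*}
J=\log (R/T).
\end{equation*}
We call the pair $(T,R)$ {\em admissible} if
\begin{equation}\label{eq:adm}
(\log\log T)^3\le J\le(\log T)^2 .
\end{equation}
For example, $T^2=R^{\gamma}$ is admissible for large $R$, for every
$0<\gamma<2$. The mean density of the values of $q$ near $T^2$ is
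asymptotic to
\begin{equation*}
\mathfrak d=\frac{J}{2\sqrt\alpha}.
\end{equation*}
Our main result is that these values obey the Poisson law.

\begin{theorem}\label{thm:poisson}
Let $\Lambda$ be any lattice of covolume one. For almost every
$\alpha>0$ the following holds as $T\to\infty$ with $(T,R)$
admissible. Let $\lambda_1\le\dots\le\lambda_n$ be the values in
$[T^2,2T^2]$ taken by $q$ at the points of $\Lambda$ with $x>0$ and
$0<y\le R$. Then $n\sim\mathfrak d\,T^2$, and for all $s>0$ and all
integers $k\ge0$,
\begin{equation}\label{eq:poisson}
\frac1{T^2}\meas\Big\{u\in[T^2,2T^2]:\
\#\{i:\,u<\lambda_i\le u+s/\mathfrak d\}=k\Big\}
\longrightarrow\frac{s^k}{k!}e^{-s},
\end{equation}
\begin{equation}\label{eq:gaps}
\frac1n\#\{i<n:\ \mathfrak d\,(\lambda_{i+1}-\lambda_i)>s\}
\longrightarrow e^{-s}.
\end{equation}
\end{theorem}

\begin{corollary}\label{cor:forms}
Almost every real indefinite binary quadratic form $Q$ has the
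following property for all $0<\gamma<2$. Take the values
$Q(m,n)\in[R^\gamma,2R^\gamma]$ with $m^2+n^2\le R^2$, one for each
pair $\pm(m,n)\in\Z^2$. As $R\to\infty$, the distribution of the gaps
between consecutive values, divided by their mean, tends to
$e^{-s}ds$.
\end{corollary}

To our knowledge, a gap distribution had not been established for the
real values of a generic quadratic form of any signature.

For the mesoscopic regime, let $N(t,\rho)$ be the number of points of
$\Lambda$ in the annulus
\begin{equation*}
\{x>0,\quad 0<y\le R,\quad t^2<q(x,y)\le(t+\rho)^2\},
\end{equation*}
let $A(t,\rho)$ be the area of this annulus, and put
\begin{equation*}
S(t,\rho)=\frac{N(t,\rho)-A(t,\rho)}{\sqrt t},\qquad
\sigma^2=\frac{J\rho}{\sqrt\alpha}.
\end{equation*}

\begin{theorem}\label{thm:gauss}
Let $\Lambda$ be any lattice of covolume one. For almost every
$\alpha>0$ the following holds. If $T\to\infty$ with $(T,R)$
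admissible, and $\rho\to0$ with $\rho\ge T^{-1/30}$, then for every
interval $\A$,
\begin{equation*}
\frac1T\meas\Big\{t\in[T,2T]:\ \frac{S(t,\rho)}{\sigma}\in\A\Big\}
\longrightarrow\frac1{\sqrt{2\pi}}\int_{\A}e^{-x^2/2}dx .
\end{equation*}
\end{theorem}

\paragraph{Remarks:}
1. The form is fixed in these statements, and the exceptional set of
$\alpha$ does not depend on how $R$ and $\rho$ vary with $T$.

2. The results fall short of the original conjectures in two ways. The
proof needs $J\to\infty$, so it applies neither to ellipses nor to
$\gamma=2$. Also, theorem \ref{thm:gauss} covers only part of the
mesoscopic range. We have not optimized the exponent $1/30$.

\medskip
We now describe the proof. Cut the annulus into about $J$ blocks,
according to the size of $\log y$. Changing $\alpha$ by $s$ changes
$q$ by $sy^2$. Hence there is a scale of $s$ which thoroughly shuffles
the values in a given block, and leaves all much lower blocks almost
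at rest. Each block is therefore nearly uncorrelated with {\em any
bounded function} of the much lower ones. We use this to compute the
characteristic function one block at a time. Only correlations of low
order are needed: an upper bound for pairs in theorem
\ref{thm:poisson}, and the fourth moment in theorem \ref{thm:gauss}.

The underlying principle is the one behind the martingale treatment of
lacunary series \cite{PS}. It is closely related to the use of mixing
of diagonal flows by Dolgopyat and Fayad \cite{DF}, Dolgopyat, Fayad
and Vinogradov \cite{DFV}, and Bj\"orklund and Gorodnik \cite{BG}.
Those authors prove Poisson and Gaussian laws for small values of
products of linear forms, when the lattice is the random variable.
Here the lattice and the form are fixed, the radius is random, and the
test functions oscillate on a scale which is a negative power of $T$.

Section \ref{sec:count} contains the counting lemmas. The proof of
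theorem \ref{thm:gauss} follows the plan of \cite{HR,W}. A smooth
version of $S$ is defined in section \ref{sec:smooth}, shown to be
Gaussian in section \ref{sec:dist}, and compared with $S$ in sections
\ref{sec:asym} and \ref{sec:unsmooth}. Theorem \ref{thm:poisson} is
proved in section \ref{sec:micro}, which depends only on section
\ref{sec:count}.

\section{Some counting lemmas}\label{sec:count}

It suffices to consider $\alpha$ in a fixed compact dyadic interval in
$(0,\infty)$. We write $\EE$ for the average over this interval.
Implied constants may depend on the interval and on $\Lambda$. The
letters $c$ and $C$ denote positive constants which may change from
line to line, and $e(z)=e^{2\pi iz}$. Put
\begin{equation*}
G=\lfloor J^{2/5}\rfloor .
\end{equation*}
By \eqref{eq:adm}, $J\ll e^{\epsilon G}$ and $e^{G}\ll T^{\epsilon}$
for every $\epsilon>0$.

We shall prove our estimates on a discrete set of parameters:
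\begin{equation}\label{eq:grid}
\begin{gathered}
T\in\{e^{\sqrt i}:\,i\ge1\},\qquad
J\in\Z\cap\big[\tfrac12(\log\log T)^3,\,(\log T)^2\big],\\
L\in\{e^{i/J}:\,i\ge0\}\cap[1,T^{1/30}].
\end{gathered}
\end{equation}
The parameter $L$ will be close to $1/\rho$.

\paragraph{Definition:} A set of $\alpha$, depending on the parameters
\eqref{eq:grid}, is {\em rare} if its measure is $O(e^{-cG})$.

\medskip
For a given $J$ there are only $\exp(O(J^{1/3}))$ choices of $T$ and
$L$. By the Borel--Cantelli lemma, almost every $\alpha$ lies outside
a given rare set as soon as $T$ is large.

For real $\theta$, let $\Lambda_\theta$ be the image of $\Lambda$
under $(x,y)\mapsto(x,\sqrt\alpha\,y)$ followed by the hyperbolic
rotation through $-\theta$. This map sends the point
\begin{equation}\label{eq:polar}
x=r\cosh\theta,\qquad \sqrt\alpha\,y=r\sinh\theta
\end{equation}
to $(r,0)$. Let $1/Y_j$ be the length of a shortest nonzero vector of
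$\Lambda_j$. Counting along lines parallel to that vector, we see that
a convex set $B$ of diameter at most $z$ satisfies
\begin{equation}\label{eq:convex}
\#(\Lambda_j\cap B)=\alpha^{-1/2}\operatorname{area}(B)+O(1+zY_j).
\end{equation}
The dual lattice $\Lambda_j^*$ is similar to $\Lambda_j$, and obeys
the same formula with $\alpha^{1/2}$ in place of $\alpha^{-1/2}$.

\begin{lemma}\label{lem:height}
We have $\EE Y_j\ll1$ for $j\ge0$. Moreover, for almost every
$\alpha$,
\begin{equation}\label{eq:height}
\sum_{0\le j\le n}Y_j^{3/2}\ll_\alpha n\qquad(n\ge1).
\end{equation}
\end{lemma}

\begin{proof}
Put $a=\sqrt\alpha$. If $Y_j\ge Y$ with $Y$ large, then some nonzero
$v=(x,y)\in\Lambda$ has $|x-ay|\ll e^{-j}/Y$ and
$|y|\asymp|v|\ll e^j/Y$. Each $v$ allows a set of $\alpha$ of measure
$O(e^{-j}/(Y|v|))$. The total is $O(Y^{-2})$, which gives the first
claim.

In coordinates along the two asymptotes,
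\begin{equation*}
\Lambda_j=\begin{pmatrix}e^j&0\\0&e^{-j}\end{pmatrix}
\begin{pmatrix}1&0\\1&2a\end{pmatrix}
\begin{pmatrix}1&-a\\0&1\end{pmatrix}\Lambda .
\end{equation*}
On the space of lattices of covolume one, the reciprocal of the
shortest length belongs to $L^{3/2}$. By Birkhoff's theorem, the
analogue of \eqref{eq:height} holds along the diagonal orbit of almost
every lattice. This property is preserved by lower triangular
matrices. By Fubini's theorem it therefore holds at almost every point
of every orbit of the upper unipotent group.
\end{proof}

The next lemma is the main arithmetic input.

\begin{lemma}\label{lem:pairs}
Fix $C\ge1$, and let $N^2\ge E\ge1$, $0<w\le CE$ and $Z>0$. Consider
the pairs of distinct points $v=(x,y)$, $v'=(x',y')$ of $\Lambda$ in
the first quadrant with
\begin{gather*}
N\le y\le eN,\qquad 0\le\log(y'/y)\le Z,\\
0<q(v),\,q(v')\le CE,\qquad |q(v)-q(v')|\le w.
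\end{gather*}
The mean number of such pairs with $v,v'$ not proportional is
$O(EwZ+w^2)$. The mean number of proportional pairs with
$q(v)\ge E/C$ is $O(w\log 2N)$.
\end{lemma}

\begin{proof}
For nonzero $h\in\Lambda$ and $X\gg|h|$,
\begin{equation}\label{eq:lines}
\#\{v\in\Lambda:\ |v|\le X,\ 0<|\det(h,v)|\le D\}\ll DX/|h|.
\end{equation}
Indeed, if $h$ is $k$ times a primitive vector, these points lie on at
most $2D/k$ lines, with $O(kX/|h|)$ points on each.

Write $\tau=y'/y$ and $d=xy'-x'y$. We have $x\asymp y$, $x'\asymp y'$
and
\begin{equation}\label{eq:det}
y'^2q(v)-y^2q(v')=d\,(xy'+x'y).
\end{equation}
Hence $|d|\ll Ez$ whenever $\tau-1\le z$ and $z\ge w/E$. We claim that
the number of non-proportional pairs with $\tau-1\le z$ which occur
for at least one $\alpha$ is
\begin{equation}\label{eq:cand}
O(Ez^2N^2).
\end{equation}
If $z\ge1$, there are $O(N^2)$ choices of $v$, and then $O(Ez^2)$
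choices of $v'$ by \eqref{eq:lines}. If $z<1$, the difference
$h=v'-v=(\tau-1)v-(d/y,0)$ has length $O(zN)$. For each $h$ there are
$O(EzN/|h|)$ choices of $v$, and summing over $h$ gives
\eqref{eq:cand}.

A pair with $z/2<\tau-1\le z$ occurs for a set of $\alpha$ of measure
at most
\begin{equation*}
\frac{2w}{y'^2-y^2}\ll\frac{w}{N^2z(1+z)}.
\end{equation*}
These pairs contribute $O(Ew\min(z,1))$, and the sum over dyadic
$z\ge w/E$ is $O(EwZ)$. A pair with $\tau-1\le w/E$ occurs for a set
of measure $O(E/N^2)$, since $0<q(v)\le CE$. By \eqref{eq:cand} these
pairs contribute $O(w^2)$.

Finally, let $v=kv_0$ and $v'=k'v_0$ with $v_0$ primitive. Then
$0<k'-k\ll kw/E$. The number of such pairs is
$\ll (w/E)\sum_{|v_0|\ll N}N^2|v_0|^{-2}$, and each occurs for a set
of measure $O(E/N^2)$.
\end{proof}

\section{Smoothing}\label{sec:smooth}

In sections \ref{sec:smooth}--\ref{sec:unsmooth} we write
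$\langle f\rangle=\frac1T\int_T^{2T}f(t)\,dt$, and $\|f\|_p$ for the
corresponding norms.

Put $\kappa=1/\alpha$, and let
$\Gamma=\{(x,y):\,(x,-y)\in\Lambda^*\}$. This lattice does not depend
on $\alpha$. Let $\Gamma^+$ be the set of $\xi=(x,y)\in\Gamma$ of the
form
\begin{equation*}
x=\nu\cosh\vartheta,\qquad\sqrt\kappa\,y=\nu\sinh\vartheta,\qquad
\nu>0,\quad\vartheta\ge0.
\end{equation*}
We call $\nu=\nu(\xi)=\sqrt{x^2-\kappa y^2}$ the {\em frequency} of
$\xi$. Lemma \ref{lem:pairs} applies to $\nu^2$, with $\Gamma$ and
$\kappa$ in place of $\Lambda$ and $\alpha$.

We shall see in section \ref{sec:asym} that $S$ is close to a
trigonometric sum with these frequencies. Most of its variance comes
from $\nu\asymp1/\rho$. This suggests the following smooth version.
Fix a real function $\psi\in C_c^1(0,\infty)$ and an integer $K\ge1$.
Let $\Gamma_K^+$ consist of the elements of $\Gamma^+$ which are at
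most $K$ times a primitive vector. For $0\le j<J$ put
\begin{equation*}
X_j(t)=\frac1{L\sqrt J}
\sum_{\substack{\xi\in\Gamma_K^+\\ Le^j\le y<Le^{j+1}}}
\psi\Big(\frac{\nu}{L}\Big)\cos\Big(2\pi\nu t+\frac\pi4\Big),
\qquad
\tilde S=\sum_{0\le j<J}X_j .
\end{equation*}
We refer to the range $Le^j\le y<Le^{j+1}$ as block $j$. Let
$\sigma_j^2$ be half the sum of the squares of the coefficients of
$X_j$, and let $\tilde\sigma^2=\sum_j\sigma_j^2$.

\begin{theorem}\label{thm:smooth}
Fix $\psi$, $K$ and $\lambda\in\R$. For $\alpha$ outside a rare set,
\begin{equation*}
\big\langle e^{i\lambda\tilde S}\big\rangle
=e^{-\lambda^2\tilde\sigma^2/2}+O\big(G/\sqrt J\big).
\end{equation*}
\end{theorem}

\section{The distribution of $\tilde S$}\label{sec:dist}

In this section constants may depend on $\psi$, $K$ and $\lambda$. Fix
a compact interval in $(0,\infty)$ whose interior contains the support
of $\psi$. Let $\Xi_j$ be the set of $\xi\in\Gamma_K^+$ in the blocks
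$\max(0,j-G),\dots,j$ for which $\nu/L$ lies in this interval.

Each block contains $O(L^2)$ points of $\Gamma_K^+$ with $\nu\ll L$,
for {\em every} $\alpha$. Indeed, an area preserving linear map takes
them into a disc of radius $O(L)$. In such a disc the directions of
non-proportional lattice vectors differ by $\gg L^{-2}$. In particular
\begin{equation*}
\#\Xi_j\ll GL^2,\qquad\sigma_j^2\ll1/J .
\end{equation*}

\paragraph{Definition:} A {\em combination} is a sum
$\sum_{i=1}^4\epsilon_i\nu(\xi_i)$, with $\epsilon_i\in\{0,\pm1\}$ and
all the $\xi_i$ in the same set $\Xi_j$. It is {\em trivial} if, for
each ray from the origin, the sum of $\epsilon_i\xi_i$ over the
$\xi_i$ on that ray vanishes. We call $\alpha$ {\em resonant} if some
non-trivial combination is less than $\Delta=e^{2G}/T$ in absolute
value.

\medskip
Put $X_i=0$ for $i<0$, and define
\begin{gather*}
F_j=\exp\Big(i\lambda\sum_{i<j}X_i\Big),\qquad
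V_j=\sum_{j-G\le i<j}X_i,\\
\Pi_j=i\lambda X_j-\lambda^2\big(\tfrac12(X_j^2-\sigma_j^2)+X_jV_j\big).
\end{gather*}
We shall use the inequality
\begin{equation}\label{eq:MV}
\Big\|\sum_kc_ke(\mu_kt)\Big\|_2^2\ll\sum_k|c_k|^2 .
\end{equation}
It holds when the distinct $\mu_k$ are at least $1/T$ apart and each
is repeated a bounded number of times \cite{MV}. For non-resonant
$\alpha$ it applies to $X_j$, $V_j$ and $\Pi_j$, and to the
non-constant parts of $X_j^2$ and $V_j^2$. The repetitions are bounded
because a ray contains at most $K$ points of $\Gamma_K^+$. Thus
\begin{equation}\label{eq:norms}
\|X_j\|_4\ll J^{-1/2},\qquad\|V_j\|_4\ll(G/J)^{1/2},\qquad
\|\Pi_j\|_2\ll1 .
\end{equation}

\begin{proof}[Proof of theorem \ref{thm:smooth}]
By lemma \ref{lem:res} and proposition \ref{prop:sweep} below, we may
assume that $\alpha$ is not resonant, and that
$|\langle F_{j-G}\Pi_j\rangle|\le J^{-2}$ for all $j$. Since
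$F_{j+1}-F_j=F_{j-G}\,e^{i\lambda V_j}(e^{i\lambda X_j}-1)$, Taylor's
formula gives
\begin{equation*}
F_{j+1}-F_j=F_{j-G}\big(\Pi_j-\tfrac12\lambda^2\sigma_j^2\big)
+O\big(|X_j|(|X_j|+|V_j|)^2\big).
\end{equation*}
We also have $|F_j-F_{j-G}|\ll|V_j|$. Averaging and using
\eqref{eq:norms}, we obtain
\begin{equation*}
\langle F_{j+1}\rangle
=\big(1-\tfrac12\lambda^2\sigma_j^2\big)\langle F_j\rangle
+O(GJ^{-3/2}).
\end{equation*}
The theorem follows by iterating this from $F_0=1$.
\end{proof}

\subsection{Resonances}

\begin{lemma}\label{lem:res}
The set of resonant $\alpha$ is rare.
\end{lemma}

\begin{proof}
Fix $j$, and let $\kappa=\kappa_0+e^{-2j}s$, where $0\le s\le s_0$ and
$s_0$ is a small constant. The points which belong to $\Xi_j$ for some
such $s$ satisfy $\nu\asymp L$ for all such $s$. There are $O(GL^2)$
of them.

After collecting the terms on each ray, a non-trivial combination
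takes the form
\begin{equation*}
\phi(s)=\sum_{i=1}^kc_i\nu_i(s),\qquad 1\le k\le4,\quad|c_i|\asymp1,
\end{equation*}
where $\nu_i=\nu(\xi_i)$ and no two of the $\xi_i=(x_i,y_i)$ are
proportional. Put $p_i=e^{-2j}y_i^2/\nu_i^2$, so that $p_i\ll1$. The
derivative $\phi^{(m)}$ is a fixed nonzero multiple of
$\sum_ic_i\nu_ip_i^m$. Therefore $c_1\nu_1\prod_{i\ge2}(p_1-p_i)$ is a
linear combination of $\phi,\phi',\phi'',\phi'''$ with bounded
coefficients.

The identity \eqref{eq:det}, with $|d|\ge1$, gives
$|p_1-p_i|\gg L^{-2}e^{-2G}$. Hence for every $s$,
\begin{equation*}
\max_{0\le m\le3}|\phi^{(m)}(s)|\gg L^{-5}e^{-6G}.
\end{equation*}
The function $\phi$ is algebraic of bounded degree. So $[0,s_0]$
splits into $O(1)$ intervals, on each of which a single $m$ attains
the maximum. On an interval where $|\phi^{(m)}|\ge B$ with $m\ge1$,
the set $\{|\phi|<\Delta\}$ has measure $O((\Delta/B)^{1/m})$. Thus
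$|\phi|<\Delta$ on a set of measure $O((\Delta L^5e^{6G})^{1/3})$.

There are $O(G^4L^8)$ combinations. Summing over them and over $j$, we
find that the proportion of resonant $\alpha$ is
\begin{equation*}
\ll JG^4e^{3G}(L^{29}/T)^{1/3}\ll T^{-1/100}.\qedhere
\end{equation*}
\end{proof}

\subsection{Moving the frequencies}

The frequencies of $\Pi_j$ form a sparse set. We move $\kappa$ so that
they sweep out a much larger set while $F_{j-G}$ hardly changes, and
then apply Plancherel's theorem.

\begin{proposition}\label{prop:sweep}
Outside a rare set, $|\langle F_{j-G}\Pi_j\rangle|\le J^{-2}$ for all
$0\le j<J$.
\end{proposition}

\begin{proof}
Fix $j$, and cut the range of $\kappa$ into intervals $I$ of length
\begin{equation*}
\ell\asymp\frac{e^{G}}{TLe^{2j}}.
\end{equation*}
By lemma \ref{lem:res} we may discard the intervals consisting
entirely of resonant values. In each remaining interval choose a
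non-resonant $\kappa_0$. By Markov's inequality it suffices to show
that the integral of $|\langle F_{j-G}\Pi_j\rangle|$ over all the
remaining intervals is $O(e^{-cG})$.

A frequency $\nu\asymp L$ in block $i$ has derivative
\begin{equation}\label{eq:speed}
\partial_\kappa\nu=-y^2/(2\nu),\qquad
|\partial_\kappa\nu|\asymp Le^{2i}.
\end{equation}
For $i\le j$ it moves by $O(e^G/T)=o(\Delta)$ on $I$. Hence only
points of the sets $\Xi_i$ at $\kappa_0$ contribute on $I$, and
\eqref{eq:MV} remains applicable throughout $I$. It gives
$\|\partial_\kappa X_i\|_2\ll TLe^{2i}$. Let $F$ be the value of
$F_{j-G}$ at $\kappa_0$. Then, for $\kappa\in I$,
\begin{equation*}
\|F_{j-G}-F\|_2\ll\ell\sum_{i<j-G}TLe^{2i}\ll e^{-G}.
\end{equation*}
We may therefore replace $F_{j-G}$ by $F$.

The frequencies of $\Pi_j$ are $\pm\nu(\xi)$,
$\pm(\nu(\xi)+\nu(\xi'))$ and $\pm(\nu(\xi)-\nu(\xi'))$. Here $\xi$
lies in block $j$, $\xi'\in\Xi_j$, and $\xi'\ne\xi$ in the last case.
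Put $\delta=e^{-G/2}$. Call a difference {\em slow} if, at $\kappa_0$,
the ratio of the derivatives \eqref{eq:speed} of $\nu(\xi')$ and
$\nu(\xi)$ is within $\delta$ of $1$. These derivatives change by a
factor $1+O(e^G/T)$ on $I$. So every frequency $\mu_k$ of $\Pi_j$
other than a slow difference satisfies
$|\partial_\kappa\mu_k|\gg\delta Le^{2j}$ on $I$.

Write $\hat F(\mu)=\langle F(t)e(\mu t)\rangle$. Since $|F|=1$, we
have $\int_\R|\hat F|^2=1/T$. The intervals $\mu_k(I)$ have bounded
overlap, and so
\begin{equation*}
\frac1\ell\int_I\sum_k|\hat F(\mu_k(\kappa))|^2d\kappa
\ll\frac1{\ell\delta Le^{2j}}\int_\R|\hat F|^2\ll e^{-G/2}.
\end{equation*}
The squares of the coefficients of $\Pi_j$ have a bounded sum. By the
Cauchy--Schwarz inequality, these frequencies contribute $O(e^{-G/4})$
on average over $I$.

If there are $n$ slow differences, they contribute $O(\sqrt n/L^2)$ by
\eqref{eq:MV}. It remains to bound the mean of $n$. Put $\tau=y'/y$.
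For a slow difference, $\tau\asymp1$ and
\begin{equation}\label{eq:slow}
\nu(\xi')^2-\tau^4\nu(\xi)^2\ll\delta L^2
\end{equation}
throughout $I$. The two points are not proportional, since the ratio
of derivatives would then be $\tau$, and $|\tau-1|\ge1/K$.

The pairs with $|\tau-1|\le\sqrt\delta$ have mean number
$O(\delta L^4)$, by lemma \ref{lem:pairs} with $E=L^2$,
$w\asymp\sqrt\delta L^2$ and $Z\asymp\sqrt\delta$. For the other
pairs, the left side of \eqref{eq:slow} is linear in $\kappa$. Its
slope is $\gg\sqrt\delta N^2$ in absolute value, where $N=Le^j$. So
each pair occurs for a set of measure $O(\sqrt\delta L^2/N^2)$. By
\eqref{eq:cand} there are $O(L^2N^2)$ such pairs. Hence the mean of
$n$ is $O(\sqrt\delta L^4)$, and the slow differences contribute
$O(e^{-G/8})$.
\end{proof}

\section{An asymptotic formula for $S$}\label{sec:asym}

In this section and the next, $\alpha$ satisfies \eqref{eq:height},
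and constants may depend on $\alpha$. In particular $Y_j\ll J$ for
$j\ll J$. Define $\Theta(t)$ by $t\sinh\Theta(t)=\sqrt\alpha R$. On
$[T,2T]$ we have $\Theta=J+O(1)$ and $|\Theta'|\asymp1/T$. Put
$H=T^{1/9}$.

\begin{proposition}\label{prop:asym}
Under the hypotheses of theorem \ref{thm:gauss},
\begin{equation}\label{eq:asym}
S(t,\rho)=\frac{2}{\pi\sqrt\alpha}
\sum_{\substack{\xi\in\Gamma^+\\ \nu\le H,\ \vartheta\le\Theta(t)}}
\frac{\sin\pi\rho\nu}{\nu^{3/2}}
\cos\Big(2\pi\nu\Big(t+\frac\rho2\Big)+\frac\pi4\Big)+\mathcal E(t),
\end{equation}
where $\mathcal E(t)/\sigma\to0$ in probability for $t$ uniform in
$[T,2T]$.
\end{proposition}

\begin{proof}
We have $\sigma\gg T^{-1/60}$ and $J\le(\log T)^2$. So an error
$O(T^{7/16}(\log T)^C)$ in $N(t,\rho)$ is negligible, whether it holds
pointwise or in mean over $t$.

{\em Cutting the annulus.} In the coordinates \eqref{eq:polar} the
annulus is $t<r\le t+\rho$, $0<\theta\le\Theta(r)$. We may replace
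$\Theta(r)$ by $\Theta(t)$. This alters a set of bounded diameter in
the plane of $\Lambda_{\Theta(t)}$, and costs $O(J)$.

Call a nonzero $\xi=(\xi_1,\xi_2)\in\Lambda_\theta^*$ {\em
exceptional} if $|\xi_1|\le T^{1/8}$ and $|\xi_2|\le T^{-1/4}$. Call
$\theta$ {\em good} if there is no exceptional vector. As $\theta$
runs over a unit interval, a given dual vector $\xi$ is exceptional on
a set of measure $O(T^{-1/4}/|\xi|)$. Hence all $\theta$ in the
interval are good, apart from a set of measure $O(J^2T^{-1/8})$. After
discarding a set of $t$ of measure $o(T)$, we may assume that
$\Theta(t)$ is good. We cut the annulus into $O(J)$ pieces at good
angles, chosen independently of $t$, one in each interval
$[j,j+\frac12]$ with $j\ge1$.

{\em Poisson summation.} Consider the $j$-th piece in the plane of
$\Lambda_j$. It is
\begin{equation*}
\Omega=\{r(\cosh\theta,\sinh\theta):\ t<r\le t+\rho,\
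\theta_1<\theta\le\theta_2\},\qquad\theta_1,\theta_2=O(1).
\end{equation*}
Let $\Psi\ge0$ be a smooth, even, compactly supported function of mass
one. Convolve the indicator of $\Omega$ with $M^2\Psi(M\,\cdot)$,
where $M=T^{3/5}$. The count changes by at most the number of lattice
points within $O(1/M)$ of the boundary. The straight sides give
$O(J)$. The arcs give $O(T/M)$ in mean over $t$, since there are
$O(T^2)$ relevant points. Both are negligible. By Poisson summation,
the smoothed count minus its main term is
\begin{equation*}
\alpha^{-1/2}\sum_{\xi\in\Lambda_j^*\setminus\{0\}}
\hat{\mathbf 1}_\Omega(\xi)\,\hat\Psi(\xi/M).
\end{equation*}

Put $\varphi(\theta)=\xi_1\cosh\theta+\xi_2\sinh\theta$, so that
$|\varphi'|+|\varphi''|\asymp|\xi|$. The divergence theorem expresses
$\hat{\mathbf 1}_\Omega(\xi)$ as an integral over the boundary. The
side at $\theta_i$ contributes
$O(|\xi|^{-1}\min(1,|\varphi(\theta_i)|^{-1}))$. The arcs contribute
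$W(t+\rho)-W(t)$, where
\begin{equation*}
W(r)=\frac{ir}{2\pi|\xi|^2}\int_{\theta_1}^{\theta_2}
(\xi_1\cosh\theta-\xi_2\sinh\theta)\,e(-r\varphi(\theta))\,d\theta .
\end{equation*}
The phase has a stationary point in $(\theta_1,\theta_2]$ exactly when
$\pm\xi$ corresponds to an element of $\Gamma^+$ with $\vartheta-j$ in
this interval. In that case $|\xi|\asymp\nu$. For the plus sign,
$\varphi(\theta)=\nu\cosh(\theta+j-\vartheta)$, and stationary phase
\cite[\S5.5]{Hu} gives for $W(r)$ the main term
\begin{equation}\label{eq:main}
\frac{i\sqrt r}{2\pi\nu^{3/2}}\,e\big(-r\nu-\tfrac18\big).
\end{equation}
For the minus sign we get the complex conjugate, and otherwise there
is no main term. In every case the error is
\begin{equation}\label{eq:err}
\ll\frac1{|\xi|^2}+\sum_{i=1,2}
\min\Big(\frac{\sqrt T}{|\xi|^{3/2}},\
\frac1{|\xi|\,|\varphi'(\theta_i)|}\Big).
\end{equation}

{\em The error terms.} A unit square contains $O(J)$ points of
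$\Lambda_j^*$, and $|\xi|\gg1/J$. So for a linear form $l$ of norm
$\asymp1$,
\begin{equation*}
\sum_{\xi\ne0}|\hat\Psi(\xi/M)|\,|\xi|^{-1}\min(1,|l(\xi)|^{-1})
\ll(\log T)^C .
\end{equation*}
This disposes of the sides and of the first term in \eqref{eq:err}.
With an extra factor $T^{1/4}$, it also disposes of the terms with
$|\varphi'(\theta_i)|>T^{-1/4}$. The terms with
$|\varphi'(\theta_i)|\le T^{-1/4}$ and $|\varphi(\theta_i)|>T^{1/8}$
contribute $O(JT^{7/16})$.

Only exceptional vectors remain. They can occur only in the first
piece, at the angle $0$. Any two of them have determinant $o(1)$, so
they are multiples of one vector, of length $\gg1$. For them
$|\varphi''|\asymp|\xi|$ on the whole piece. Apply the second
derivative test to $W$, and also directly to the integral over
$\Omega$. This gives
\begin{equation*}
\hat{\mathbf 1}_\Omega(\xi)\ll\sqrt T\,|\xi|^{-1/2}\min(\rho,|\xi|^{-1}).
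\end{equation*}
The corresponding main terms obey the same bound. The sum over the
multiples of one vector is $O(\sqrt{T\rho})=o(\sigma\sqrt T)$, since
$J\to\infty$.

In \eqref{eq:main} we may replace $\sqrt{t+\rho}$ by $\sqrt t$ at
negligible cost. Adding up the pieces, we obtain \eqref{eq:asym}, with
the condition $\nu\le H$ replaced by a weight. The weight does not
depend on $t$, and is both $1+O(\nu/M)$ and $O((1+\nu/M)^{-10})$. By
trivial estimates it may be replaced by $1$ for $\nu\le H$, and by $0$
for $\nu>T$.

{\em The high frequencies.} Here we argue as in \cite{B}. Consider the
terms with $\nu\asymp V$ coming from one piece, where $H\le V\le T$.
There are $O(V^2)$ of them. We claim that $O(JV^{2/3})$ of them have
$\nu$ in any interval of length $1/T$.

Indeed, these vectors lie within $O(1/T)$ of an arc of length $O(V)$
and curvature $\asymp1/V$. Along a subarc of length $cV^{1/3}$ any
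three of them span a triangle of very small area, so they are
collinear. A line meets the neighbourhood of the arc in at most two
segments of bounded length, and these contain $O(J)$ points. This
proves the claim.

The condition $\vartheta\le\Theta(t)$ restricts each term to an
interval of $t$. So the mean of the product of two terms is
$O(V^{-3}\min(1,(T|\nu-\nu'|)^{-1}))$, and the mean square of the sum
is $O(JV^{-1/3}\log T)$. Summing the norms over dyadic $V$ and over
the pieces gives $O(T^{-1/54}(\log T)^C)=o(\sigma)$.
\end{proof}

\section{Unsmoothing}\label{sec:unsmooth}

\begin{lemma}\label{lem:orth}
For $\alpha$ outside a rare set, for all complex numbers $c_\xi$ and
all intervals $I_\xi$,
\begin{equation*}
\Big\|\sum_{\substack{\xi\in\Gamma^+\\ \nu\le H,\ \vartheta\le2J}}
c_\xi\mathbf 1_{I_\xi}(t)\,e(\nu t)\Big\|_2^2\ll\sum|c_\xi|^2 .
\end{equation*}
\end{lemma}

\begin{proof}
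Split the points into two groups, those with $y\le H$ and those with
$y>H$. It suffices to show that within each group the frequencies are
$T^{-2/3}$ apart. The lemma then follows by expanding the square for
each group. Put $w=2HT^{-2/3}$. We bound the mean number of pairs with
$|\nu^2-\nu'^2|\le w$.

The first group has $O(H^4)$ pairs. For each of them,
$\nu^2-\nu'^2=(x^2-x'^2)-\kappa(y^2-y'^2)$, and one of the two
brackets is $\gg1$ in absolute value. So each pair occurs for a set of
measure $O(w)$, and the total is $O(T^{-1/9})$.

In the second group, lemma \ref{lem:pairs} with $E=H^2$ bounds the
mean number of non-proportional pairs by $O(J^2H^2w)=O(T^{-1/4})$. For
proportional pairs, $|\nu-\nu'|$ is itself the frequency of a point on
the same ray. So it is $\gg1/Y_j$ for some $j\le2J$. Outside a rare
set all these $Y_j$ are at most $\sqrt T$.
\end{proof}

\begin{proof}[Proof of theorem \ref{thm:gauss}]
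Increase $T$ to the next value allowed in \eqref{eq:grid}. This
changes the distribution of $S$ by $o(1)$. Replace $J$ by its integer
part, and let $L$ be the largest allowed value with $L\le1/\rho$. Then
$\rho L\to1$.

We take $\psi$ from a countable dense family, and $\lambda$ rational.
For almost every $\alpha$, the conclusions of lemma \ref{lem:orth} and
theorem \ref{thm:smooth} then hold for each $\psi$, $K$, $\lambda$ and
all large $T$.

Let $n(z)$ be the number of $\xi\in\Gamma^+$ with $\nu\le z$ and
$\vartheta\le J'$, where $J'=J+O(1)$. The part of this region with
$j\le\vartheta\le j+1$ is a difference of convex sets of diameter
$O(z)$ in the plane of $\Lambda_j^*$. It contains no points unless
$zY_j\gg1$. So \eqref{eq:convex} and \eqref{eq:height} give
\begin{equation}\label{eq:n}
\begin{aligned}
n(z)&\ll J(z^2+z^{3/2})&&(z>0),\\
n(z)&=\tfrac12\sqrt\alpha\,J'z^2+O(Jz)&&(z\ge1).
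\end{aligned}
\end{equation}

After division by $\sigma$, the coefficients in \eqref{eq:asym} become
\begin{equation*}
\alpha^{-1/4}\rho J^{-1/2}\,b(\rho\nu),\qquad
b(z)=\frac{2\sin\pi z}{\pi z^{3/2}}.
\end{equation*}
Note that $\frac12\int_0^\infty b(z)^2z\,dz=1$. By \eqref{eq:n}, the
measures
\begin{equation*}
\frac{\rho^2}{\sqrt\alpha J}\sum_{\vartheta\le J'}\delta_{\rho\nu}
\end{equation*}
converge to $z\,dz$, and give mass $O(z^2+z^{3/2})$ to $(0,z]$. Since
$b(z)^2\ll\min(z^{-1},z^{-3})$, the integrals of $b^2$ near $0$ and
near $\infty$ are uniformly small.

Given $\epsilon>0$, choose $\psi$ with
$\int(b-\psi)^2z\,dz<\epsilon^2$. We compare the coefficients above
with those of $\alpha^{-1/4}\tilde S(t+\rho/2)$. On the support of
$\psi(\nu/L)$, the conditions $L\le y<Le^J$ and
$\vartheta\le\Theta(t)$ differ only in bounded ranges of $\vartheta$.
These ranges contain $o(JL^2)$ points. By \eqref{eq:n}, the number of
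points outside $\Gamma_K^+$ is at most
\begin{equation*}
\sum_{k>K}n(CL/k)\ll_\psi JL^2K^{-1/2}.
\end{equation*}
Hence, for $K$ large and then $T$ large, the coefficients of the
difference have sum of squares $O(\epsilon^2)$.

It follows that $\alpha^{-1/2}\tilde\sigma^2=1+O(\epsilon)$. By lemma
\ref{lem:orth}, the main term of $S/\sigma$ is within $O(\epsilon)$ of
$\alpha^{-1/4}\tilde S(t+\rho/2)$ in $L^2$. The same lemma shows that
$\|\tilde S\|_2\ll1$, so theorem \ref{thm:smooth} extends from
rational to real $\lambda$, with error $o(1)$. Together with
proposition \ref{prop:asym}, this gives
\begin{equation*}
\big\langle e^{i\lambda S/\sigma}\big\rangle
=e^{-\lambda^2/2}+O_\lambda(\epsilon)+o(1)
\end{equation*}
for every real $\lambda$. Since $\epsilon$ is arbitrary, the theorem
follows from L\'evy's continuity theorem.
\end{proof}

\section{The microscopic regime}\label{sec:micro}

In this section $E=T^2$ and
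$\langle f\rangle=\frac1E\int_E^{2E}f(u)\,du$. Constants are again
independent of $\alpha$. Block $j$ is now the set
\begin{equation*}
D_j=\{(x,y)\in\Lambda:\ x>0,\ Te^j\le y<Te^{j+1}\},\qquad G\le j<J .
\end{equation*}
It does not depend on $\alpha$. By \eqref{eq:convex},
\begin{equation}\label{eq:first}
\#\{v\in D_j:\ E/4\le q(v)\le4E\}\ll E+TY_j .
\end{equation}
Let $w\ll E$, and consider pairs of distinct points $v,v'$ with
$v\in D_j$, both values in $[E/4,4E]$, $|q(v)-q(v')|\le w$ and
$0\le\log(y'/y)\le Z$. By lemma \ref{lem:pairs} their mean number is
\begin{equation}\label{eq:second}
O(EwZ+w^2+wT).
\end{equation}

\begin{proposition}\label{prop:gen}
Fix $\eta>0$ and $\phi\in C_c^1(\R)$ with $0\le\phi\le1$. Put
$\phi_v(u)=\phi(J(q(v)-u))$. For $\alpha$ outside a rare set,
\begin{equation*}
\Big\langle\prod_{G\le j<J}\,\prod_{v\in D_j}(1-\phi_v)\Big\rangle
=\exp\Big(-\frac1{2\sqrt\alpha}\int\phi\Big)+O_\phi(\eta+G/J).
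\end{equation*}
\end{proposition}

The proof needs two lemmas.

\subsection{The local density}

The first lemma says that the values from one block have the expected
density in most short intervals. It rests on the orthogonality of
transversal strips, which is also the basis of Davidson's work on line
processes \cite{Da}.

\begin{lemma}\label{lem:density}
Let $I\subset[Te^j,Te^{j+1})$ be an interval, and let
$1\le W\le E^{1/5}$. For each $v\in D_j$ with $y\in I$, let $f_v$ be a
function supported in $[-W,W]$, with $|f_v|\le1$ and $\int f_v=B$.
Then
\begin{equation*}
\EE\Big\langle\Big|\sum_{y\in I}f_v(q(v)-u)
-B\int_I\frac{dy}{2\sqrt{u+\alpha y^2}}\Big|\Big\rangle\ll\sqrt W .
\end{equation*}
\end{lemma}

\begin{proof}
Let $1\le U\ll E^{3/4}$. For $v\in D_j$ let $g_v$ be supported in
$[-U,U]$, with $|g_v|\le1$ and $\int g_v=0$. We claim that
\begin{equation}\label{eq:meanzero}
\EE\Big\langle\Big|\sum_vg_v(q(v)-u)\Big|^2\Big\rangle
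\ll U+\frac{U^3\log E}{E}.
\end{equation}
Majorize the average by an integral against a Lipschitz cutoff
$\chi(\alpha,u/E)$, and expand the square. The diagonal terms give
$O(U)$.

Consider a pair with $z=|\log(y'/y)|>0$. The map
$(\alpha,u)\mapsto(q(v)-u,\,q(v')-u)$ is an affine bijection of the
plane. So the product of the two terms has integral zero over the
plane. It is supported on a parallelogram, on which $\alpha$ and $u/E$
vary by $O(U/(zE))$. When this quantity is small, we subtract from
$\chi$ its value at one point of the parallelogram. Thus, compared
with the trivial bound on a slightly larger range of $(\alpha,u)$,
each pair gains a factor $\min(1,U/(zE))$. By \eqref{eq:second}, the
off-diagonal terms are
\begin{equation*}
\ll\frac UE\sum_z(EUz+U^2+UT)\frac{U}{zE}
\ll\frac{U^3\log E}{E}+\frac{U^2}{T}.
\end{equation*}
Here $z$ runs dyadically over $[U/E,1]$, and the term $z=U/E$ includes
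all pairs with smaller $z$. Since $U^2/T\le U+U^3/E$, this proves
\eqref{eq:meanzero}.

Let $k_U=U^{-1}\mathbf 1_{[0,U)}$, and choose $W_1=2^nW\asymp E^{3/4}$.
Write
\begin{equation*}
f_v-Bk_{W_1}=(f_v-Bk_W)+B\sum_{0\le i<n}(k_{2^iW}-k_{2^{i+1}W}).
\end{equation*}
Apply \eqref{eq:meanzero} to each term. We may then replace $f_v$ by
$Bk_{W_1}$, with an error of $L^2$ norm
$O(\sqrt W+WE^{-1/8}\log E)=O(\sqrt W)$.

Finally, the region $x>0$, $u\le q<u+W_1$, $y\in I$ is a difference of
two convex sets of diameter $O(T)$ in the plane of $\Lambda_j$. So
\eqref{eq:convex} evaluates the remaining sum, with error
$O(WE^{-1/4}Y_j)$. This is acceptable by lemma \ref{lem:height}.
\end{proof}

\subsection{Concentration}

Let $\ell_j$ be the largest power of $2$ not exceeding $e^{-2j}/E$.
Changing $\alpha$ by $\ell_j$ moves the values in block $j$ by
$\asymp1$.

\begin{lemma}\label{lem:conc}
Let $Z_j$, $G\le j<J$, be real functions of $\alpha$. Suppose that each
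of the following has mean $O(e^{-cG})$, uniformly in $j$ and $s$:
\begin{enumerate}
\item[(a)] $(|Z_j|-C)_+$, for some constant $C$;
\item[(b)] $|Z_j(\alpha+s)-Z_j(\alpha)|$, for $0\le s\le\ell_{j+G}$;
\item[(c)] the positive part of
$\ell_{j-G}^{-1}\int_0^{\ell_{j-G}}Z_j(\alpha+s)\,ds$.
\end{enumerate}
Then for every fixed $\eta>0$ the set where $\sum_jZ_j>\eta J$ is rare.
\end{lemma}

\begin{proof}
By (a) we may truncate, and assume $|Z_j|\le C$. Let $\EE_i$ be the
conditional expectation with respect to the dyadic intervals of length
$\ell_i$. By (b), $|Z_j-\EE_{j+G}Z_j|$ has mean $O(e^{-cG})$. Replacing
$Z_j$ by the sliding average in (c) changes $\EE_{j-2G}Z_j$ by
$O(e^{-2G})$. So the positive part of $\EE_{j-2G}Z_j$ also has mean
$O(e^{-cG})$. Hence, outside a rare set,
\begin{equation*}
\sum_jZ_j\le1+\sum_jd_j,\qquad d_j=\EE_{j+G}Z_j-\EE_{j-2G}Z_j .
\end{equation*}
In each residue class modulo $3G$, the $d_j$ form a sequence of
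$O(J/G)$ bounded martingale differences. By the Azuma--Hoeffding
inequality, their sum exceeds $\eta J/(6G)$ with probability at most
$\exp(-c\eta^2J/G)$. Since $J/G\ge G$, the lemma follows.
\end{proof}

\subsection{The Poisson law}

\begin{proof}[Proof of proposition \ref{prop:gen}]
Take $D_i$ to be empty for $i<G$, and put
\begin{equation*}
F_j=\prod_{i<j}\prod_{v\in D_i}(1-\phi_v),\qquad
n_j=\sum_{v\in D_j}\phi_v,\qquad
m=\frac1{2\sqrt\alpha J}\int\phi .
\end{equation*}
Let $p_j=\sum\phi_v\phi_{v'}$, where the sum is over $v\in D_j$ and
$v'\ne v$ in $D_{j-2G}\cup\dots\cup D_j$. Inserting the factors of
block $j$ one at a time, we see that
\begin{equation}\label{eq:step}
0\le n_jF_{j-2G}-(F_j-F_{j+1})\le\min(n_j,p_j).
\end{equation}
Define
\begin{equation*}
U_j=J\big\langle(n_j-m)F_{j-2G}\big\rangle,\qquad
P_j=J\big\langle\min(n_j,p_j)\big\rangle .
\end{equation*}
Outside a rare set, \eqref{eq:first} gives $\langle n_i\rangle\ll1/J$
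for all $i$, and therefore $\langle F_{j-2G}-F_j\rangle\ll G/J$. Then
\eqref{eq:step} becomes
\begin{equation*}
\langle F_{j+1}\rangle=(1-m)\langle F_j\rangle-U_j/J
+O(P_j/J+G/J^2).
\end{equation*}
Iterating, we obtain
\begin{equation*}
\langle F_J\rangle=e^{-mJ}-\frac1J\sum_j(1-m)^{J-1-j}U_j
+O\Big(\frac1J\sum_jP_j+\frac GJ\Big).
\end{equation*}
It therefore suffices to verify the hypotheses of lemma \ref{lem:conc}
for $\pm U_j$ and for $P_j-CG/J$. The factors $(1-m)^{J-1-j}$ do not
affect these hypotheses, being bounded and Lipschitz in $\alpha$.

Below, {\em small} means that the absolute value has mean $O(e^{-cG})$
over $\alpha$ and $u$. Powers of $J$ do not affect smallness. By
\eqref{eq:first} and \eqref{eq:second},
\begin{equation}\label{eq:L2}
\EE\langle n_j^2\rangle\ll1 .
\end{equation}

{\em Hypothesis (a)} follows from \eqref{eq:first} and $\EE Y_j\ll1$.

{\em Hypothesis (b).} Change $\alpha$ by at most $\ell_{k+G}$. Then
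every value in a block $i\le k$ moves by $O(e^{-2G})$, and each
$\phi_v$ changes by $O(Je^{-2G})$. By \eqref{eq:first} and
\eqref{eq:second}, the changes in $n_k$, in $p_k$ and in $F_i$ for
$i\le k$ are small. Since $0\le F_i\le1$, the change in $F_i$ is also
small in mean square. Taking $k=j$ and using \eqref{eq:L2} gives (b).

{\em Hypothesis (c) for $\pm U_j$.} Put $\ell=\ell_{j-G}$ and
$W=e^{2G}$, so that $\ell y^2\asymp W$ on $D_j$. By the preceding
paragraph with $k=j-2G$, we may keep $F_{j-2G}$ fixed while $\alpha$
moves by at most $\ell$. The sliding average of $n_j$ is
$\sum_vf_v(q(v)-u)$, where
\begin{equation*}
f_v(z)=\frac1\ell\int_0^\ell\phi\big(J(z-sy^2)\big)\,ds .
\end{equation*}
This function is $O(1/W)$, is supported in $|z|\le10W$, and has
integral $J^{-1}\int\phi$. By lemma \ref{lem:density}, the sliding
average equals $m(1+O(e^{-2j}))$ up to an error of mean $O(W^{-1/2})$.
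Since $j\ge G$, this gives (c).

{\em Hypothesis (c) for $P_j-CG/J$.} Let a bar denote the average over
the shifts $(\alpha+s,u+h)$, with $0\le s\le\ell$ and $0\le h\le W$.
The extra average over $h$ changes $P_j$ by a quantity of mean
$O(JW/E)$. So we must show that $\overline{\min(n_j,p_j)}$ is at most
$CG/J^2$ plus a small term.

Cut the blocks $j-2G,\dots,j$ into consecutive strips of length
$\delta=1/\lceil e^{G/4}\rceil$ in $\log y$. By \eqref{eq:second}, the
pairs in equal or adjacent strips make a small contribution to $p_j$.
Let $p_j'$ be the contribution of the other pairs.

Let $N_a=N_a(\alpha,u)$ be the number of points in strip $a$ with
$|q-u|\le10W$. By lemma \ref{lem:density} and Markov's inequality, we
have $N_a\ll W\delta$ for all $a$, except on a set of $(\alpha,u)$ of
probability
\begin{equation*}
\ll\frac G\delta\cdot\frac{\sqrt W}{W\delta}\ll Ge^{-G/2}.
\end{equation*}
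On this exceptional set we use the bound $\bar n_j$, whose
contribution is small by \eqref{eq:L2}.

Now let $v\in D_j$ and $v'$ lie in non-adjacent strips $a$ and $b$.
The set of $(s,h)$ on which $\phi_v\phi_{v'}\ne0$ has area
$O(J^{-2}|y^2-y'^2|^{-1})$, and
\begin{equation*}
\ell\,|y^2-y'^2|\gg W\min(1,|a-b|\delta).
\end{equation*}
There are $1/\delta$ choices of $a$ and $O(G/\delta)$ choices of $b$.
So outside the exceptional set,
\begin{equation*}
\overline{p_j'}\ll\frac1{J^2W^2}
\sum_{|a-b|\ge2}\frac{N_aN_b}{\min(1,|a-b|\delta)}\ll\frac G{J^2}.
\end{equation*}
This gives (c), and completes the proof.
\end{proof}

\begin{proof}[Proof of theorem \ref{thm:poisson}]
Let $\alpha$ satisfy \eqref{eq:height}. Summing \eqref{eq:convex} over
the blocks, we find that the number of values in $[aE,bE]$ is
asymptotic to $\mathfrak d(b-a)E$, for any fixed $0<a<b$. In
particular $n\sim\mathfrak dE$.

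As before, we may move $T$ and $J$ to the set \eqref{eq:grid}. Only
$O(GE)=o(JE)$ of the values of size $\asymp E$ come from points outside
the blocks $D_j$. So these points may be ignored in windows of length
$O(1/J)$.

Apply proposition \ref{prop:gen} to a countable dense family of $\phi$
and to a sequence $\eta\to0$. For $u$ uniform in $[E,2E]$, consider
the point process formed by the numbers $J(q(v)-u)$. Its intensity is
bounded. For almost every $\alpha$, its generating functional
converges to that of the Poisson process of intensity
$1/(2\sqrt\alpha)$. Hence it converges in distribution to this Poisson
process, and \eqref{eq:poisson} follows.

Put $g_i=\mathfrak d(\lambda_{i+1}-\lambda_i)$. The case $k=0$ of
\eqref{eq:poisson} says that
\begin{equation*}
\frac1n\sum_{i<n}(g_i-s)_+\longrightarrow e^{-s}\qquad(s>0).
\end{equation*}
The functions on the left are convex in $s$, so their right
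derivatives converge as well. This is \eqref{eq:gaps}.
\end{proof}

\begin{proof}[Proof of corollary \ref{cor:forms}]
After one of countably many integral changes of variables, and a
scaling, $Q=(m+\beta n)^2-\alpha n^2$ with $0\le\beta\le1$. The disc
may be replaced by the condition $|n|\le R$, since this affects a
bounded number of blocks. The pairs $\pm(m,n)$ with $n\ne0$ correspond
to the points $(|m+\beta n|,n)$ with $n>0$. These are the points in
the first quadrant of the two lattices
\begin{equation*}
\Lambda^{\pm}=\{(m\pm\beta n,\,n):\ m,n\in\Z\}.
\end{equation*}

We repeat the argument of this section for their union, with twice the
density. Now $\EE$ includes an average over $\beta$, and the
martingale in lemma \ref{lem:conc} is formed for each fixed $\beta$.
The only new point is to check \eqref{eq:second} for pairs with one
point in each lattice.

For such a pair, the determinant in the proof of lemma
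\ref{lem:pairs} is $d=mn'-m'n\pm2\beta nn'$. For fixed $m$, $n$, $n'$,
the number of $m'$ with $|d|\le D$ has mean $2D/n$ over $\beta$. Since
$m\ll n\asymp N$, each choice of $(n,n')$ gives $O(D)$ pairs in mean.
This proves \eqref{eq:cand} in mean for $n\ne n'$, and these pairs are
then treated as before. For $n=n'$ we have $|d|\ll w$. This gives
$O(Nw)$ pairs in mean, each occurring for a set of $\alpha$ of measure
$O(E/N^2)$. Their contribution is $O(wT)$, which \eqref{eq:second}
allows.
\end{proof}

\begin{thebibliography}{99}

\bibitem{ABR} C. Aistleitner, V. Blomer and M. Radziwi\l\l, Triple
correlation and long gaps in the spectrum of flat tori, {\em J. Eur.
Math. Soc.} 26 (2024).

\bibitem{BT} M. V. Berry and M. Tabor, Level clustering in the regular
spectrum, {\em Proc. Roy. Soc. London A} 356 (1977).

\bibitem{BG} M. Bj\"orklund and A. Gorodnik, Poisson approximation and
Weibull asymptotics in the geometry of numbers, arXiv:2201.05116.

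\bibitem{B} P. Bleher, On the distribution of the number of lattice
points inside a family of convex ovals, {\em Duke Math. J.} 67 (1992).

\bibitem{BL1} P. Bleher and J. Lebowitz, Energy-level statistics of
model quantum systems: universality and scaling in a lattice-point
problem, {\em J. Statist. Phys.} 74 (1994).

\bibitem{BL2} P. Bleher and J. Lebowitz, Variance of number of lattice
points in random narrow elliptic strip, {\em Ann. Inst. H. Poincar\'e
Probab. Statist.} 31 (1995).

\bibitem{Da} R. Davidson, Construction of line processes: second-order
properties, in {\em Stochastic Geometry}, Wiley, 1974.

\bibitem{DF} D. Dolgopyat and B. Fayad, Deviations of ergodic sums for
toral translations II. Boxes, {\em Publ. Math. IH\'ES} 132 (2020).

\bibitem{DFV} D. Dolgopyat, B. Fayad and I. Vinogradov, Central limit
theorems for simultaneous Diophantine approximations, {\em J. \'Ec.
polytech. Math.} 4 (2017).

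\bibitem{EMM} A. Eskin, G. Margulis and S. Mozes, Quadratic forms of
signature $(2,2)$ and eigenvalue spacings on rectangular $2$-tori,
{\em Ann. of Math.} 161 (2005).

\bibitem{HB} D. R. Heath-Brown, The distribution and moments of the
error term in the Dirichlet divisor problem, {\em Acta Arith.} 60
(1992).

\bibitem{HR} C. P. Hughes and Z. Rudnick, On the distribution of
lattice points in thin annuli, {\em Int. Math. Res. Not.} 2004,
no.~13, 637--658.

\bibitem{Hu} M. N. Huxley, {\em Area, Lattice Points, and Exponential
Sums}, Oxford University Press, 1996.

\bibitem{KMW} W. Kim, J. Marklof and M. Welsh, Values of ternary
quadratic forms at integers and the Berry--Tabor conjecture for
3-tori, arXiv:2601.03209.

\bibitem{Ma} P. Major, Poisson law for the number of lattice points in
a random strip with finite area, {\em Probab. Theory Related Fields}
92 (1992).

\bibitem{Mk} J. Marklof, Pair correlation densities of inhomogeneous
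quadratic forms, {\em Ann. of Math.} 158 (2003).

\bibitem{Mi} N. Minami, On the Poisson limit theorems of Sinai and
Major, {\em Comm. Math. Phys.} 213 (2000).

\bibitem{MV} H. L. Montgomery and R. C. Vaughan, Hilbert's inequality,
{\em J. London Math. Soc.} (2) 8 (1974).

\bibitem{PS} W. Philipp and W. Stout, Almost sure invariance
principles for partial sums of weakly dependent random variables,
{\em Mem. Amer. Math. Soc.} 161 (1975).

\bibitem{Sa} P. Sarnak, Values at integers of binary quadratic forms,
in {\em Harmonic Analysis and Number Theory} (Montreal, 1996), CMS
Conf. Proc. 21, 1997.

\bibitem{Si} Ya. G. Sinai, Poisson distribution in a geometric
problem, {\em Adv. Soviet Math.} 3 (1991).

\bibitem{W} I. Wigman, The distribution of lattice points in elliptic
annuli, {\em Q. J. Math.} 57 (2006).

\end{thebibliography}

\end{document}
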